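\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\cc{\mathbb C}
\def\zz{\mathbb Z}
\def\la{\lambda}
\def\ph{\varphi}
\def\eps{\varepsilon}
\def\mcd{\mathcal D}
\def\mct{\mathcal T}
\def\mcf{\mathcal F}
\def\im{\operatorname{Im}}

\title{On integrable dual billiards near pencils of conics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Tabachnikov conjectured that every integrable dual billiard is defined by a pencil of conics. His conjecture contains the Birkhoff Conjecture on the plane, the sphere and the hyperbolic plane, and its analogue for outer billiards. We prove that {\it Tabachnikov's Conjecture holds in a neighborhood of every pencil}. We assume neither an algebraic integral nor an invariant area, and we need integrability only on an arbitrary prescribed interval of rotation numbers. This gives the local Birkhoff Conjecture near all closed conics, circles included, on the sphere, in the hyperbolic plane and for outer billiards. Near a circle the main step is arithmetic: Galois conjugation spreads integrability from a short interval to all but finitely many resonances, and this produces a rational first integral.
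\end{abstract}
\tableofcontents

\section{Introduction}

\subsection{Main results}

The Birkhoff Conjecture predicts that if a collar of the boundary of a convex billiard is foliated by caustics, then the boundary is a conic. It makes sense on the plane, the sphere and the hyperbolic plane. For integrals polynomial in the velocity it was proved on all three surfaces by Glutsyuk \cite{gl}, who completed work of Bolotin, Bialy and Mironov. A proof for the plane without this restriction is given in the recent preprints \cite{oa1,oa2}. The two curved cases are open, and so is the case of outer billiards. All four problems belong to the following projective setting.

\begin{definition}
An {\it oval} is a closed convex $C^\infty$ curve with non-zero curvature in an affine chart of $\mathbb{RP}^2$. A {\it dual billiard} is an oval $\gamma$ with a smooth family of non-trivial projective involutions of its tangent lines, each fixing the tangency point. The space of dual billiards carries the $C^\infty$ topology.
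\end{definition}

\begin{example}\label{ex}
1) Let $\gamma$ be a conic in a pencil without real base points. On each tangent line there is an involution exchanging the two intersection points with every conic of the pencil. Such a dual billiard is said to be {\it of pencil type}.

2) The central symmetries of the tangent lines define the {\it outer billiard}.

3) A billiard with positively curved boundary on the plane, the sphere or the hyperbolic plane is projectively dual to a dual billiard. Its involutions exchange the intersection points with the absolute \cite[Section 2]{gl}. Tables bounded by conics give billiards of pencil type.
\end{example}

{\bf Tabachnikov's Conjecture} \cite[Conjecture 4.3]{bmmt}. {\it Let an exterior collar of $\gamma$ be foliated by ovals, $\gamma$ being a leaf, and let the involutions preserve every leaf. Then the dual billiard is of pencil type.}

\medskip
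We work with a weaker assumption. A {\it $(p,r)$-orbit} is a closed polygon with $r$ sides tangent to $\gamma$, such that the involution of each side exchanges its two vertices and the tangency points make $p$ turns around $\gamma$.

\begin{definition}
Let $J\subset(0,\frac12)$ be an interval of positive length. A dual billiard is {\it $J$-integrable} if for every reduced fraction $p/r\in J$ each tangent line is a side of a $(p,r)$-orbit.
\end{definition}

For an ordinary billiard this means that each boundary point is a vertex of an $r$-periodic trajectory with rotation number $p/r$. An annulus foliated by invariant ovals gives $J$-integrability, whether or not it is adjacent to $\gamma$ (Proposition \ref{fol}). Our main result is the following.

\begin{theorem}\label{main}
For every interval $J\subset(0,\frac12)$, every dual billiard of pencil type has a neighborhood in which all $J$-integrable dual billiards are of pencil type.
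\end{theorem}

\begin{corollary}\label{c1}
On the sphere and in the hyperbolic plane, a $J$-integrable billiard whose boundary is sufficiently close to a given closed conic, possibly a circle, is bounded by a conic.
\end{corollary}

\begin{corollary}\label{c2}
An oval that is sufficiently close to a given ellipse and has a $J$-integrable outer billiard is an ellipse.
\end{corollary}

Together with the Euclidean theorem of \cite{oa1,oa2}, this also settles the case of small curved tables that are not assumed close to conics. We state it after rescaling.

\begin{corollary}\label{c3}
Let $\mathcal K$ be a $C^\infty$-compact set of plane ovals, and let $a>0$. Equip a disk containing them with the Beltrami--Klein metric of constant curvature $K$. If $|K|$ is small enough, then every oval in $\mathcal K$ that has a collar foliated by convex caustics with rotation numbers covering $(0,a)$ is a conic.
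\end{corollary}

\begin{remark}
Theorem \ref{main} is local, and its neighborhood depends on $J$. We do not prove Tabachnikov's Conjecture, or the Birkhoff Conjecture on curved surfaces, for arbitrary tables. The preprints \cite{oa1,oa2} are used only in Corollary \ref{c3}.
\end{remark}

\subsection{Sketch of proof of Theorem \ref{main} and plan of the paper}

A pencil has a rational integral $\mu=Q_1/Q_0$. After a perturbation, the leading change of $\mu$ at one reflection is a function of a special form, which we call a density (Section 2). Integrability forces its sums over periodic orbits to vanish.

In Section 3 we find all such densities when the pencil has four distinct base points. They turn out to be coboundaries of rational functions. It follows that {\it pencils are not infinitesimally rigid}: they depend on 9 parameters, while the linearized problem has 13 independent solutions. The four extra directions are obstructed at second order. To show this we classify densities of every degree.

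For the pencil of concentric circles and a short interval $J$, the linearized problem leaves many Fourier modes free. We rescale a supposed sequence of counterexamples towards a complex base point and get a non-linear formal billiard, which is studied in Section 4. Its resonances are roots of unity. Galois conjugation shows that all but finitely many of them carry curves of periodic points. As a consequence, the invariant foliation extends algebraically to the whole plane and has a rational integral. Glutsyuk's classification \cite{gl2} then applies. The main theorems are proved in Section 5.

\subsection{Historical remarks}

The Birkhoff Conjecture first appeared in print in Poritsky's paper \cite{por}. Bialy \cite{b1,b2} showed that a foliation of the whole phase cylinder forces a circle, on all three surfaces. Bialy and Mironov \cite{bm3} treated centrally symmetric plane tables foliated up to the 4-periodic curve. The polynomial version was solved in \cite{bol,bm1,bm2,gl}, and its analogue for outer billiards in \cite{gs}. Dual billiards are dual to Tabachnikov's projective billiards \cite{tab}. Glutsyuk \cite{gl2} proved Tabachnikov's Conjecture for foliations with a rational integral.

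Local rigidity of Euclidean ellipses was proved by Avila, De Simoi and Kaloshin \cite{adk} and by Kaloshin and Sorrentino \cite{ks}, using all the rotation numbers $1/r$, $r\ge3$. Thin collars were studied in \cite{hks} and by Koval \cite{kov}. The closest result to ours is due to Huang \cite{hu}. It treats an arbitrary interval $J$ for Euclidean tables near a non-circular ellipse, with explicit finite smoothness. These papers use the length of periodic orbits, which has no counterpart for a general dual billiard.

Several ideas below come from this literature. Normalization followed by interpolation is taken from \cite{adk}, and complex singularities were used in \cite{ks}. The pairing of two impacts at a focal point appears in \cite{hu}. Continuation by means of finite chains of reflections appears in \cite{oa2}; our linear version is Abel's elimination from web geometry. Conjugation of roots of unity was used in \cite{kov} to study finite linear systems.

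\section{Preliminaries: pencils and densities}

\subsection{The billiard map}

Put $X=z_1+iz_2$, $Y=z_1-iz_2$ and $x=e^{i\ph}$. A prime denotes $d/d\ph$ unless we say otherwise, and $\|\cdot\|_s$ is the $C^s$ norm. If $h(\ph)$ is the support function of $\gamma$, its tangent lines are parametrized by
\begin{equation}\label{XY}
X=x\bigl(h+i(h'+\la)\bigr),\qquad Y=x^{-1}\bigl(h-i(h'+\la)\bigr).
\end{equation}
In the coordinate $u=1/\la$ the involutions have the form $\sigma(\ph,u)=(\ph,-u-g(\ph))$. Thus a dual billiard is a pair of functions $f=(h,g)$.

Let $\tau$ replace the tangent line by the other tangent line through the same point. If the latter has angle $\ph+\psi$, then
\begin{equation}\label{lapsi}
\la=\frac{h(\ph+\psi)-h(\ph)\cos\psi}{\sin\psi}-h'(\ph).
\end{equation}
The billiard map $T=\sigma\circ\tau$ is a smooth twist map of the annulus $0\le\psi\le2\pi$. A function $S$ on the plane is $\tau$-invariant, so
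$$\Delta S:=S-S\circ\sigma=S-S\circ T^{-1}.$$
Hence $\Delta S$ has zero sum over every periodic orbit.

\begin{proposition}\label{fol}
Let an annulus be foliated by invariant ovals surrounding $\gamma$, and let $J$ lie strictly between the rotation numbers of two leaves. Then the billiard is $J$-integrable.
\end{proposition}
\begin{proof}
The leaves lift to invariant graphs over the $\ph$-circle. On each segment $\ph=\mathrm{const}$ between the two leaves, the function $\ph\circ T^r-\ph-2\pi p$ changes sign. A zero of this function and its image under $T^r$ have the same $\ph$ and lie on the same graph. So they coincide.
\end{proof}

\subsection{Pencils}

A pencil without real base points can be diagonalized. We may therefore assume that $\gamma$ is the unit circle and that the pencil is spanned by
$$Q_0=XY-1,\qquad Q_1=XY+cX^2+\tilde cY^2,$$
with $\tilde c=\bar c$, $|c|<\frac12$. The pencil with $c=0$ is called {\it circular}. We will also need the complex {\it one-sided} pencils, for which $\tilde c=0\ne c$. Set
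$$P=Q_1|_\gamma=1+cx^2+\tilde cx^{-2},\qquad \mu=Q_1/Q_0,\qquad w=Pu+P'/2 .$$
On a tangent line $Q_0=\la^2$ and $\mu=Pu^2+P'u+2-P$. So the billiard is $f_c=(1,P'/P)$, the involution $\sigma$ changes the sign of $w$, and
\begin{equation}\label{w}
w^2=\mu P-1+4c\tilde c .
\end{equation}
Let $\mcd=w\,\partial_\ph$ be the derivation along the levels of $\mu$. Both $\sigma$ and $\tau$ reverse it.

A real billiard $f_c$ is dual to the Euclidean billiard in an ellipse, so the following facts are classical. For $\mu>1+2|c|$ the branch $w>0$ is an invariant graph. In the angle $\theta$ with $d\theta$ proportional to $d\ph/w$, the map is $\theta\mapsto\theta+t$. The function $t(\mu)$ is an analytic diffeomorphism onto $(0,\pi)$. All other interior orbits have rotation number at least $\frac12$. By the twist property,
\begin{equation}\label{twist}
\partial_t(\ph\circ T^n)\ne0\quad\text{at fixed }\ph,\text{ for every }n\neq0 .
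\end{equation}

Now let $c\neq0$, and let $C_\mu$ be the smooth compact complex curve (\ref{w}), with $\mu$ generic. For a real pencil it is elliptic and $T$ is a translation. For a one-sided pencil it is rational and $T$ fixes the two points over $x=0$. The simple zeros $e$ of $P$ are the simple base points of the pencil. Over $e$ there are two points of $C_\mu$: a fixed point $p_e$ of $\tau$, and $Tp_e=\sigma p_e$.

\begin{lemma}\label{focus}
Let $p(\mu)\in C_\mu$ be a holomorphic family of points over a fixed $x_*$, with $x_*\ne0$ in the one-sided case. For $j\ne0$ the function $x(T^jp(\mu))$ is non-constant, unless $\{p,T^jp\}=\{p_e,Tp_e\}$ for some $e$.
\end{lemma}
\begin{proof}
The function is algebraic. As $\mu\to\infty$, the curve $C_\mu$ tends to $\tilde w^2=P$, where $\tilde w=w/\sqrt\mu$, and $T$ tends to the identity. So a constant value must be $x_*$. For generic $\mu$ the point $p$ is not periodic, hence $T^jp=\sigma p$. In the limit $p=\sigma p$, that is, $P(x_*)=0$.
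\end{proof}

\subsection{Densities and variations}

\begin{definition}
A {\it density of degree $m$} is a function $M=w\sum_{i=0}^m\mu^iA_i(\ph)$; we allow $A_m=0$. It is {\it balanced on $J$} if it has zero sum over every periodic orbit of the pencil with rotation number in $J$.
\end{definition}

Densities are exactly the $\sigma$-odd polynomials in $u$. Substituting $u=(w-P'/2)/P$ gives
\begin{equation}\label{top}
\Delta\bigl(Bu^{2d}+B'u^{2d-1}+\dots\bigr)=w\bigl(2(B/P^d)'\mu^{d-1}+\dots\bigr),
\end{equation}
where the dots are terms of lower degree. This applies to $F/Q_0^d$ for any polynomial $F(X,Y)$ of degree at most $2d$, with $B=F|_\gamma$.

Perturb $f_c$ to $f_c+\eps v$, where $v=(a,b)$. On the new tangent line
$$Q_0=\la^2+2\eps(a+a'\la)+O(\eps^2).$$
By (\ref{top}), the $\eps$-derivative of $\Delta\mu$ at $\eps=0$ is
\begin{equation}\label{L}
Lv=w\bigl(-2b+\ell(a)-4\mu\,(a/P)'\bigr),
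\end{equation}
where $\ell$ is a linear differential operator of order at most one. For $c=0$ we get
\begin{equation}\label{L0}
Lv=-2w\bigl(b+2(\mu-1)a'\bigr),\qquad \mu=1/\sin^2(t/2).
\end{equation}

For a polynomial $F$ of degree at most 4, define $v_F=(a,b)$ by the conditions
$$a=F|_\gamma/(2P),\qquad Lv_F=-\Delta(F/Q_0^2).$$
They are compatible and determine $b$, by (\ref{top}) and (\ref{L}). The variations of pencils are the $v_F$ with $F=Q_0F_1-Q_1F_0$, $\deg F_i\le2$. The kernel of $L$ is spanned by $v_{Q_1^2}$.

\begin{lemma}\label{second}
For the billiard $f_c+\eps v_F$ one has $\Delta(\mu+\eps F/Q_0^2)=\eps^2q(F)+O(\eps^3)$. Here $q(F)$ is a density of degree $2$ with $A_2=-2(F^2/P^4)'$.
\end{lemma}
\begin{proof}
The left side is odd under the perturbed involution, and its terms of orders $0$ and $1$ vanish. So $q(F)$ is odd under the unperturbed involution. It is a polynomial in $u$ of degree at most 6. The variation of the involution contributes terms of degree at most 3. Modulo terms of degree 4, the $\eps^2$-coefficient of $\mu+\eps F/Q_0^2$ is
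$$4\bigl(Q_1(a+a'\la)^2-F(a+a'\la)\bigr)u^6=Bu^6+B'u^5+\dots,\qquad B=-F^2/P.$$
Now apply (\ref{top}).
\end{proof}

\begin{lemma}\label{rat}
Let $c\ne0$, the pencil being real or one-sided. Let $M$ be a density of degree $m$ with coefficients rational in $x$. Suppose that on a generic $C_\mu$ it has poles only over the simple base points, and that $M+M\circ T$ is regular at every $p_e$. Then $M=\Delta(G/Q_0^{m+1})$ for a polynomial $G$ of degree at most $2m+2$.
\end{lemma}
\begin{proof}
Choose a quadratic polynomial $G_e$ equal to $P/(x-e)$ on $\gamma$, and put $s_e=G_e/Q_0$. On $C_\mu$ the only pole of $s_e$ is a double pole at $p_e$. Since $M\circ T=-M\circ\tau$, the principal part of $M$ at $p_e$ is $\tau$-invariant. Hence it is the principal part of a sum $\sum_{j\ge1}c_{ej}(\mu)s_e^j$. Every conic with finite $\mu$ is transversal to $\gamma$ at $e$. So the rational functions $c_{ej}$ have no finite poles and are polynomials.

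Let $S=\sum_{e,j}c_{ej}(\mu)s_e^j$. The $\sigma$-odd function $M-\Delta S$ has no poles on $C_\mu$, and so it vanishes. If $S\neq0$, write $S=G/Q_0^d$ with $d=\max(j+\deg c_{ej})$. On $\gamma$ the function $G/P^d$ is a non-trivial combination of the fractions $(x-e)^{-j}$, so it is not constant. Formula (\ref{top}) gives $d\le m+1$.
\end{proof}

\section{Balanced densities for non-circular pencils}

This section is devoted to the following theorem.

\begin{theorem}\label{lin}
For a real pencil with $c\neq0$, every smooth density of degree $m$ that is balanced on an interval equals $\Delta(G/Q_0^{m+1})$, where $G$ is a polynomial of degree at most $2m+2$.
\end{theorem}

We write $M=\sum_k\widehat M_k(t)e^{ik\theta}$. If $M$ is balanced on $J$, then $\widehat M_k(t)=0$ whenever $t\in2\pi J$ and $kt\in2\pi\zz$.

\subsection{Poisson summation and analyticity}

The next lemma holds for all real pencils, with constants locally uniform in $c$.

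\begin{lemma}\label{poisson}
Let $M$ be a smooth density with coefficients $A=(A_0,\dots,A_m)$. Let $m_k$ be the largest value of $|\widehat M_k(t)|$ for $t\in2\pi J$, $kt\in2\pi\zz$, or zero if there is no such $t$. Then
$$\|A\|_s\le C_s\Bigl(\|A\|_2+\sum_{k\neq0}|k|^sm_k\Bigr).$$
If all $m_k$ vanish, then $A$ is real analytic.
\end{lemma}
\begin{proof}
Take a cutoff $0\le\chi(t)\le1$ supported inside $2\pi J$ and equal to 1 on a fixed subinterval. We can arrange $|\chi^{(j)}|\le(Cs)^j$ for $j\le s+2$, see \cite[Theorem 1.4.2]{hor}. Let $\omega=\chi\mu^l/w$ with $0\le l\le m$, and put
$$\langle U\rangle_{n,\omega}(\ph)=\int\omega(\ph,t)\,U\bigl(\theta(\ph,t)+nt,t\bigr)\,dt .$$
Poisson's formula gives
\begin{equation}\label{ps}
\sum_{n\in\zz}\langle M-\widehat M_0\rangle_{n,\omega}=\sum_{k\ne0}\frac{2\pi}{|k|}\sum_{kt\in2\pi\zz}\omega(\ph,t)\,\widehat M_k(t)\,e^{ik\theta(\ph,t)} .
\end{equation}
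The $C^s$ norm of the right side is at most $C_s\sum|k|^sm_k$. We have $\langle M\rangle_{0,\omega}=\sum_iA_i\int\chi\mu^{i+l}dt$, and this Gram matrix has an inverse bounded independently of $s$. The function $\langle\widehat M_0\rangle_{0,\omega}$ is analytic, with uniform bounds. It remains to bound the $s$-th derivative of the term $n\ne0$ in (\ref{ps}) by $n^{-2}C^{s+1}s^s\|A\|_2$.

Write $M-\widehat M_0=\partial_\theta^2U$, where $U$ has zero mean in $\theta$. Integration by parts gives, for any $U_1$,
$$n\langle\partial_\theta U_1\rangle_{n,\omega}=-\langle U_1\rangle_{n,\omega_t}-\langle\partial_\theta U_1\rangle_{n,\theta_t\omega}-\langle\partial_tU_1\rangle_{n,\omega}.$$
Applying this twice, we gain a factor $n^{-2}$ and are left with brackets of derivatives of $U$ of order at most 2. In the variables $(\ph,t)$ these derivatives are holomorphic in $t$ and bounded by $C\|A\|_2$.

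By (\ref{twist}) we can integrate in $\ph_n=\ph\circ T^n$ instead of $t$. The function $t(\ph,\ph_n)$ solves $\theta(\ph_n,t)-\theta(\ph,t)=nt$. It is holomorphic in $\ph$ on disks whose radius is independent of $n$. The Jacobian is $O(1/|n|)$, and the range of $\ph_n$ has length $O(|n|)$. Differentiation in $\ph$ now acts only on holomorphic functions and on the cutoff. This gives the required bound.
\end{proof}

\subsection{Continuation up to the slit}

Let $M$ be as in Theorem \ref{lin}, with $J$ open. After a rotation $c<0$. In the disk $|x|<1$ the base points are $\pm e$, and the branch points of $w$ are $\pm l(t)$. Here $0<e<l(t)<1$, and $l$ is strictly monotone. The function $\theta(\cdot,t)$ maps the disk slit along $[-l,l]$ onto a cylinder $0<\im\theta<H(t)$.

Let $\alpha$ denote the collection of forms $A_i\,d\ph$. By Lemma \ref{poisson} it is holomorphic near $|x|=1$. Let $y(t)\le H(t)$ be the largest number such that $\alpha$ continues holomorphically to $0<\im\theta(\cdot,t)<y(t)$. We write $M_j=M(\theta+jt,t)$ and $x_j=x(\theta+jt,t)$. We use the following form of Hartogs' theorem.

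\begin{lemma}\label{hartogs}
Let $\omega$ be a continuous function on the circle with positive mean. A function holomorphic in the part of $\{\im\zeta<|\eta|\,\omega(\arg\eta)\}$ near the origin of $\cc^2$ extends holomorphically to the origin.
\end{lemma}
\begin{proof}
Expand it in powers of $\zeta+i\eps$, with $\eps>0$ small. The logarithm of the Hartogs radius $R(\eta)$ is superharmonic, and $R(\eta)\ge\eps+|\eta|\omega(\arg\eta)$ for small $\eta$. Averaging over a small circle gives $R(0)>\eps$.
\end{proof}

\begin{lemma}\label{chain}
Let $t_0\in2\pi J$, and let $M$ be holomorphic for $0\le\im\theta<y-C|t-t_0|$, with $t$ near $t_0$. Then $M=S(\theta,t)-S(\theta-t,t)$, where $S$ is holomorphic in the same cone. Let $\im\theta_0=y$. If all but finitely many $M_j$ extend holomorphically to $(\theta_0,t_0)$, then so does the sum of the remaining ones.
\end{lemma}
\begin{proof}
Put $S=\sum_{k\ne0}\widehat M_k(t)(1-e^{-ikt})^{-1}e^{ik\theta}$. The coefficients are holomorphic because $M$ is balanced. By the maximum principle on disks of radius $1/|k|$, they satisfy the same exponential bounds as $\widehat M_k$. This proves the first statement.

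Suppose that $\im\theta_1=y$ and that the $M_j$ with $|j|\le N$ are regular at $(\theta_1,t_0)$. Expressing $S$ through $S(\theta\pm Nt,t)$, we extend it locally to
$$\im\theta<y+N|\im t|-C|t-t_0| .$$
If $N>\pi C/2$, then $S$ is regular at $(\theta_1,t_0)$ by Lemma \ref{hartogs}. This applies to $\theta_1=\theta_0+nt_0$ for all large $|n|$. Finally, $\sum_{-n<j\le n}M_j=S(\theta+nt,t)-S(\theta-nt,t)$.
\end{proof}

\begin{proposition}
One has $y(t)=H(t)$ for all $t\in2\pi J$.
\end{proposition}
\begin{proof}
Otherwise $y<H$ on an interval, where $y$ is locally Lipschitz and Lemma \ref{chain} applies. Choose there a point $t_0$ at which $y$ is differentiable, with $t_0/\pi$ irrational. Let $\Gamma_t$ be the curve $\im\theta(\cdot,t)=y(t)$. Let $\Sigma\neq\emptyset$ be the set of singular points of $\alpha$ on $\Gamma_{t_0}$.

{\bf Claim 1.} {\it The set $\Sigma$ is finite.}

For $x_*\in\Sigma$ we have $y(t)\le\im\theta(x_*,t)$ near $t_0$, with equality at $t_0$. So $\im\theta_t(\cdot,t_0)$ takes a single value on $\Sigma$. If $\Sigma$ were infinite, this function would be constant on $\Gamma_{t_0}$. But $\theta_t$ is single-valued, holomorphic, and real on the unit circle, so it would be constant. This contradicts (\ref{w}), since $P$ is not constant.

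{\bf Claim 2.} {\it Near each $x_*\in\Sigma$ the $A_i$ satisfy a linear system of differential equations with meromorphic coefficients.}

By Claim 1 and Lemma \ref{chain}, a finite sum $M_0+\sum_{j\ne0}M_j$ is regular at $(x_*,t_0)$. Let $\mathcal M$ be the field of meromorphic germs at this point. By Lemma \ref{focus} it has a derivation $\partial_j$ with $\partial_jx_j=0$ and $\partial_jx_0=1$. Any finite $\mathcal M$-linear combination of functions of $x_j$ is annihilated by a monic operator in $\partial_j$ over $\mathcal M$. We remove the terms $j\neq0$ one after another in this way. What remains is a relation
$$\sum_i\mu^iA_i^{(n)}(x_0)+(\text{an $\mathcal M$-linear combination of lower derivatives})\in\mathcal M .$$
Substituting $m+1$ generic values of $\mu$ proves the claim.

Thus $\alpha$ continues along all paths in punctured neighborhoods of the points of $\Sigma$. So for $t_1$ near $t_0$ the singular points on $\Gamma_{t_1}$ belong to $\Sigma$. The set $\Sigma$ contains no base point. By Lemma \ref{focus} we can choose $t_1$ so that $x_0\in\Sigma$ implies $x_j\notin\Sigma$ for all $j\ne0$. At a singular point of $\Gamma_{t_1}$ all the $M_j$ with $j\neq0$ are then regular. By Lemma \ref{chain} so is $M_0$, and hence so is $\alpha$. This is a contradiction.
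\end{proof}

\subsection{Crossing the slit}

We now know that $\alpha$ is holomorphic in the disk off a fixed segment $[-l_0,l_0]$. We shrink $J$ so that $l(t)>l_0$. Then $M$ and $S$ are holomorphic for $0\le\im\theta<H(\operatorname{Re}t)-C|\im t|$.

\begin{proposition}\label{cross}
From either side, $\alpha$ extends holomorphically across every point $x_*\in[-l_0,l_0]$ other than $\pm e$.
\end{proposition}
\begin{proof}
By Lemma \ref{focus}, choose $t_0$ so that $\partial_tx_j\ne0$ at fixed $x_0=x_*$, for all $j\neq0$. Put $\eta=t-t_0$ and $\zeta=\pm(x_0-x_*)$, so that $\im\zeta<0$ on the given side. The functions $x_j$ and $\theta-iH(t)$ are real for real $(\zeta,\eta)$. For large $n$ consider the identity
$$M_0=S(\theta+nt,t)-S(\theta-nt,t)-\sum_{-n<j\le n,\ j\ne0}M_j .$$
For small $a>0$, each term on the right is holomorphic near the origin on one of the two sets
$$W_\pm=\{\pm\im\eta\ge0,\ \im\zeta<a|\im\eta|\}.$$
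For the two terms with $S$ this holds because $n$ is large. For $M_j$ it is clear if $x_j\notin[-l_0,l_0]$. Otherwise it holds because $x_j$ is real with both partial derivatives non-zero.

Away from the branch points, $M_0$ is a holomorphic unit times a polynomial of degree $m$ in $\mu$ whose coefficients depend only on $\zeta$. Dividing by the unit, we write this polynomial as $U_++U_-$, with $U_\pm$ holomorphic on $W_\pm$. Then $\partial_\mu^{m+1}U_+=-\partial_\mu^{m+1}U_-$ is holomorphic on $W_+\cup W_-$. By Lemma \ref{hartogs} it extends to the origin. Integrating in $\mu$ from $\eta=\pm i\eps$, we see that $U_+$ and $U_-$ extend too. Hence so does $\alpha$.
\end{proof}

\subsection{Base points. Proof of Theorem \ref{lin}}

For generic $t$ the orbit of $p_e$ passes over a base point only at $p_e$ and $Tp_e$, by Lemma \ref{focus}. By Proposition \ref{cross} and Lemma \ref{chain}, the sum $M_0+M_1$ is regular at $p_e$. Put $y_j=x_j-e$. Integrating along the levels of $\mu$, we get
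\begin{equation}\label{pair}
a(y_0,\mu)+\tilde a(y_1,\mu)=R(y_0,\mu).
\end{equation}
Here $R$ is holomorphic near $(0,\mu_0)$, and $a$, $\tilde a$ are primitives of $\sum\mu^iA_id\ph$ on the two sides of the slit.

{\it Step 1: moderate growth.} The levels of $\mu$ are given by $\mu(y_0-y_1)^2=b(y_0+y_1)+\dots$, where $b\neq0$ and the dots are higher order terms independent of $\mu$. Put $y=y_1$ and $z=\mu y$. Then $y_0/y$ is holomorphic in $(y,z)$ and equals $-1$ at the origin. The derivative in $\mu$ at fixed $y_0$ is therefore
$$D=y\bigl(\partial_z+k(y,z)(y\partial_y+z\partial_z)\bigr),$$
with $k$ holomorphic and $k(0,0)\ne0$. Write $\tilde a=\sum_{i\le m}z^ia_i(y)$. Since $D^{m+1}a=0$, equation (\ref{pair}) gives
$$\sum_iz^i(y\partial_y)^{m+1}a_i+\sum_{i,j\le m}c_{ij}(y,z)(y\partial_y)^ja_i=(yk)^{-m-1}D^{m+1}R,$$
with holomorphic algebraic $c_{ij}$. Apply $\partial_z^j=y^{-j}\partial_\mu^j$ at fixed $y$, for $0\le j\le m$, and set $\mu=\mu_0$. We obtain a linear system for the $a_i$ with a regular singularity at $0$ and a meromorphic right side. So $\tilde a$ continues around $0$ with moderate growth. By symmetry so does $a$.

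{\it Step 2: monodromy.} The increments of $a$ and $\tilde a$ after one turn add up to zero. Let $\sum\mu^ib_i(y_1)$ be the increment of $\tilde a$. For fixed $y_0$ it is thus a polynomial in $\mu$. The $b_i$ solve a homogeneous linear system with algebraic coefficients, so they continue along all paths avoiding a finite set. Fix a generic $y_0$ and let $\mu\to\infty$ along a generic path. Then $y_1-y_0\sim C\mu^{-1/2}$ with $C\neq0$. A non-constant $b_i$ with the largest $i$ would produce a non-zero term $\mu^{i-1/2}$. Hence all the $b_i$ are constant.

So both continuations of $\alpha$ are meromorphic at $e$, and likewise at $-e$. They agree beyond the ends of $[-l_0,l_0]$, so $\alpha$ is meromorphic in the disk. The same argument applies outside the disk. Thus $\alpha$ is rational, and Lemma \ref{rat} proves Theorem \ref{lin}. \qed

\section{Formal billiards at a double base point}

\subsection{Statements}

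A {\it formal billiard} is a pair $h\in1+x\cc[[x]]$, $g\in x\cc[[x]]$. The prime now means $ix\,d/dx$. The involution $\sigma$ acts on the formal neighborhood of the fiber $\{x=0\}\times\mathbb P^1_\la$. Put $\rho=e^{i\psi}$. By (\ref{lapsi}), $(x,\rho)$ are formal coordinates at all points of the fiber except $\rho=\infty$, and $\tau(x,\rho)=(\rho x,1/\rho)$. The same formula shows that $\la\circ\tau$ is regular at $\rho=0$. Therefore
$$T(x,\rho)=(\rho x,\ \rho+O(x)),$$
with coefficients polynomial in $\rho$.

A {\it resonance} is a root of unity $\zeta$ of order $r\ge3$. There is a unique curve $\rho=\zeta+O(x)$ on which $x\circ T^r=x$. Let $E_\zeta(x)$ be the restriction of $\rho\circ T^r-\rho$ to this curve. The resonance is {\it closed} if $E_\zeta=0$. By (\ref{L0}), for $r\mid k$ the coefficient of $x^k$ in $E_\zeta$ is a non-zero multiple of
\begin{equation}\label{lead}
g_k+2ik(\mu_\zeta-1)h_k,\qquad \mu_\zeta=-4\zeta/(1-\zeta)^2,
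\end{equation}
plus a polynomial in the preceding coefficients of $h$ and $g$. The numbers $\mu_\zeta$ are distinct for $\zeta\in e^{2\pi iJ}$.

\begin{theorem}\label{formal}
Let $h=1+O(x^3)$ and $g=2icx^2+O(x^3)$ for some $c\in\cc$. Let all resonances in $e^{2\pi iJ}$ be closed. Then $h=1$ and $g=P'/P$, where $P=1+cx^2$.
\end{theorem}

\begin{theorem}\label{flin}
For a one-sided pencil, let $M$ be a density of degree $m$ with $A_i\in x\cc[[x]]$. Suppose that for every resonance $\zeta\in e^{2\pi iJ}$, of order $r$, the sum $\sum_{j=1}^rM\circ T^j$ vanishes on the level of $\mu$ through $(0,\zeta)$. Then $M=\Delta(G/Q_0^{m+1})$ with $\deg G\le2m+2$.
\end{theorem}

We use three known results.

(A) (Hironaka--Matsumura \cite{hm}.) Over an algebraically closed field, every formal rational function along a line in $\mathbb P^2$ is rational.

(B) (Darboux--Jouanolou \cite{jou}.) An algebraic foliation of $\mathbb{CP}^2$ with infinitely many invariant algebraic curves has a rational first integral.

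(C) (Glutsyuk \cite{gl2}.) Let a non-linear germ of holomorphic curve carry a holomorphic dual billiard structure whose involutions preserve a non-constant rational function. Then the curve is a conic, and the structure extends to it with simple poles. Either the structure is defined by a pencil, and its residues are the multiplicities of the base points, or its residues form one of the collections
$$\textstyle(2-\frac2N,2+\frac2N)\text{ with }N\ge3,\quad(\frac32,\frac32,1),\quad(\frac43,\frac43,\frac43),\quad(\frac43,\frac53,1).$$
For $h=1$, the residue at $x=0$ equals $2-ig(0)$ in our coordinates.

\subsection{Galois conjugation of resonances}

\begin{lemma}\label{galois}
In Theorems \ref{formal} and \ref{flin}, the condition assumed for the resonances in $e^{2\pi iJ}$ holds for all but finitely many resonances.
\end{lemma}
\begin{proof}
Let $f_k\in\cc^n$ be the coefficient of $x^k$ in $(h,g)$, respectively in $(A_0,\dots,A_m)$. The condition at $\zeta$ is a sequence of polynomial equations in the $f_k$. Their coefficients lie in $K(\zeta)$, where $K=\mathbb Q(i,c)$, and are compatible with conjugation over $K$. Any $n$ distinct $k$-th roots of unity in the arc $e^{2\pi iJ}$ give linear equations that determine $f_k$ from its predecessors. This follows from (\ref{lead}), respectively from the Vandermonde determinant in the $\mu_\zeta$.

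Choose $k_0$ so that the arc contains $n$ such roots whenever $k>k_0$, and adjoin $f_1,\dots,f_{k_0}$ to $K$. Then all the $f_k$ lie in the extension of $K$ by all roots of unity. Since $K$ is finitely generated, the Galois group of this extension is open in $\prod_p\zz_p^*$. So it contains a group $\mathcal H=\prod_p\mathcal H_p$, where
$$\mathcal H_p=1+p^N\zz_p\quad(p\le p_0),\qquad\mathcal H_p=\zz_p^*\quad(p>p_0).$$
We take $p_0$ large and $2^N>k_0$.

We prove by induction on $k>k_0$ that $\mathcal H$ fixes $f_k$. It suffices to treat each $\mathcal H_p$. An element $a\in\mathcal H_p$ fixes $f_k$ if there are $n$ roots $\zeta$ of degree $k$ such that both $\zeta$ and $\zeta^a$ lie in the arc. Indeed, $f_k$ and its conjugate then solve the same $n$ equations. Such roots exist if $\mathcal H_p$ acts trivially on the $k$-th roots. Otherwise there are two cases.

Case 1): $p\le p_0$. Then $p^N\mid k$, and $a$ fixes all roots of degree $p^N>k_0$.

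Case 2): $p>p_0$. Then $p\mid k$. Let $B=\{j\bmod p:\ j/p\in J\}$ and $n(a)=|B\cap a^{-1}B|$. We show that the elements with $n(a)\ge n$ generate $\mathbb F_p^*$. If not, a non-trivial character $\chi$ equals 1 on them, and
$$\Bigl|\sum_{j\in B}\chi(j)\Bigr|^2=\sum_a\chi(a)n(a)\ge|B|^2-2np .$$
The left side is $O(p\log^2p)$ by the P\'olya--Vinogradov inequality, while $|B|\sim|J|p$. This is impossible for $p_0$ large. The induction is complete.

So the set of resonances satisfying the condition is $\mathcal H$-invariant. The $\mathcal H$-orbit of a root of large order contains a coset of a large group of roots of unity, except for at most one point. Hence it meets the arc.
\end{proof}

\subsection{Algebraization}

Call $\Phi\in\cc(\rho)((x))$ {\it tame} if it has two properties. At each point of the fiber, it lies in the fraction field of the completed local ring. For some $N$, the product $x^N\Phi$ lies in this ring at all but finitely many points.

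\begin{lemma}\label{alg}
A tame $\tau$-invariant element $\Phi$ is a rational function of the coordinates (\ref{XY}).
\end{lemma}
\begin{proof}
Clear the denominators at the exceptional points by Weierstrass polynomials. Each coefficient of the resulting series in $x$ is a polynomial in $\la$ of bounded degree. Therefore $\Phi\in\cc((x))(\la)$.

Let $\mathbb L$ be an algebraic closure of $\cc((x))$, and let $\Lambda\subset\mathbb P^2_{\mathbb L}$ be the tangent line with parameter $x$. Replace $x$ by $x+\eps$ in (\ref{XY}). The map $(\eps,\la)\mapsto(X,Y)$ is a formal isomorphism at the points of $\Lambda$ with $\la\neq0$. At $\la=0$ it is a fold, whose deck involution is $\tau$. The identity $\Phi\circ\tau=\Phi$ remains valid there, because $\tau$ is given by series in $\cc[[x,\la]]$ and is the identity on $\la=0$. So $\Phi(x+\eps,\la)$ descends to a function that is tame along $\Lambda$ in the same sense. Weierstrass polynomials again provide local denominators, so it is a formal rational function along $\Lambda$. By (A) it equals some $R\in\mathbb L(X,Y)$.

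The derivation $\partial_x-\partial_\eps$ annihilates $X$, $Y$ and $\Phi$. Hence differentiation of the coefficients in $x$ annihilates $R$, and so $R\in\cc(X,Y)$.
\end{proof}

Let $\zeta$ be any root of unity, of order $r\geq1$. Give $\rho-\zeta$ weight 1 and $x$ weight 2. The operator $(T^r)^*-1$ raises weights. Therefore
\begin{equation}\label{W}
(T^r)^*=\exp W,\qquad Wx=x\bigl(r(\rho-\zeta)/\zeta+\dots\bigr),
\end{equation}
where $W$ is a derivation of $\cc[[x,\rho-\zeta]]$ and the dots have weight at least 2. The exponential and logarithmic series also converge on $\cc((\rho-\zeta))[[x]]$.

\subsection{Proof of Theorem \ref{formal}}

{\bf Claim 1.} {\it There is an algebraic foliation $\mcf$ of $\mathbb{CP}^2$ such that $T$ preserves each of its leaves and the formal curve $\gamma$ is a leaf.}

There is a unique $T$-invariant series $I=\rho+O(x)$ in $\cc(\rho)[[x]]$. Its $k$-th coefficient is found by dividing by $\rho^k-1$, so all finite poles are roots of unity. Uniqueness gives $I\circ\sigma=I\circ\tau=1/I$. So the foliation $dI=0$ is invariant under both involutions. It is regular away from the roots of unity, including at $\rho=\infty$.

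At a root of unity $WI=0$. Thus the slope of the foliation is $W\rho/Wx$, which lies in the fraction field. At a closed resonance let $v=0$ be the curve of fixed points of $T^r$. Then $W\rho$ is divisible by $xv$, and $Wx$ is $xv$ times a unit. So the slope is regular there. By Lemma \ref{galois}, the function $dX/dY$ along the leaves is tame. It is $\tau$-invariant, hence rational by Lemma \ref{alg}. Finally, $\rho\circ T-\rho$ is divisible by $(\rho-1)^2$, so the curve $\rho=1$ is a leaf. The claim is proved.

{\bf Claim 2.} {\it The foliation $\mcf$ has a rational first integral.}

Let $d$ be its degree. Since $\gamma$ is not a line, $d\geq1$. Infinitely many formal leaves $I=\mathrm{const}$ pass through the point $x=0$ of $\gamma$. If $d=1$, then $\mcf$ comes from a linear vector field, and its Jordan form shows that this forces a rational integral. So let $d\geq2$.

A generic tangent line to $\gamma$ touches $\mcf$ at $d-1$ further points, which $\sigma$ permutes. Hence the second fixed point of $\sigma$ is their centroid in the coordinate $u$. It is a rational function $N(Q)$ of the tangency point $Q$.

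Lift $Q$ and $N$ to $\cc^3$ and write $Z=\alpha Q(x)+\beta N(x)$. Lift $\sigma$ by $\beta\mapsto-\beta$, and lift $\tau$ so that it keeps $Z$. The volume form pulls back to $\beta\,dx\,d\alpha\,d\beta$ times a function of $x$, so it is $\sigma$-invariant. Let $\Omega$ be a homogeneous polynomial form with coprime coefficients defining $\mcf$. The generic tangent line avoids the singular points of $\mcf$. So the greatest common divisor of the coefficients of the pullback of $\Omega$, as forms in $(\alpha,\beta)$, is a power of $\beta$. Since $\sigma^*\Omega$ is proportional to $\Omega$, it follows that $\sigma^*\Omega=\pm\Omega$.

Define $V$ by $i_V\mathrm{vol}=d\Omega$. This is a homogeneous field of degree $d$ that defines $\mcf$. It is tangent to the set $\beta=0$, which $\sigma$ fixes pointwise, so the sign above is plus. Hence the lifted map $T$ preserves $V$, $\Omega$ and the volume.

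Case 1): $\gamma$ is algebraic. Then $T$ is a branch of an algebraic correspondence, and the curves of periodic points at closed resonances are algebraic. On such a curve $T^rZ=\kappa Z$. The multipliers of $T^r$ in the plane are $\kappa^{d-1}$ and $\kappa^{-d-2}$, and one of them is 1. So $\kappa$ is a root of unity, and an iterate of $T$ fixes the cone over the curve pointwise. This iterate commutes with $V$ and is not the identity. Therefore $V$ is tangent to the cone, and the curve is a leaf. Now (B) applies.

Case 2): $\gamma$ is Zariski dense. Near a point $Q$ of $\gamma$ write $\Omega=I_1\,dI_2$. Then $I_1$ and $I_2$ are independent integrals of $V$. The map $T$ preserves $I_2$ and $\Omega$, so it preserves each trajectory of $V$. Order by order in $\beta$, this property and the commutation with $V$ are rational identities in $Q$. By density they hold for every generic leaf, equipped with the involutions defined by $N$. The billiard map of such a leaf acts on each nearby trajectory $Z(\theta)$ of $V$ as a shift of time.

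The chord through $Z(\theta+s)$ and $Z(\theta-s)$, for small $s$, is tangent to some leaf. So the sum of these two vectors traces a lift of that leaf as $\theta$ varies. With dots denoting time derivatives, we get
$$\det\bigl(Z(\theta+s),\ Z(\theta-s),\ \dot Z(\theta+s)+\dot Z(\theta-s)\bigr)=0 .$$
Write $\dddot Z+a_2\ddot Z+a_1\dot Z+a_0Z=0$. The term of order $s^3$ gives $a_2=0$, and the term of order $s^5$ gives $2a_0=\dot a_1$. The equation is therefore the symmetric square of an equation of order two, and the leaf is a conic. Again (B) applies, and the claim is proved.

\medskip
A rational integral of $\mcf$ is a function of $I$. So it is invariant under $T$ and $\tau$, and hence under $\sigma$. In particular $\gamma$ and its involutions are algebraic, and by (C) the curve $\gamma$ is a conic. The dual conic $(1:x^2:xh)$ meets $(1:x^2:x)$ with multiplicity at least 5, so $h=1$. The residue at $x=0$ equals 2. By (C) the structure comes from a pencil with a double base point there. Thus $g=P'/P$ for a polynomial $P$ of degree at most 2 with $P(0)=1$. The assumption on $g$ gives $P=1+cx^2$. \qed

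\subsection{Proof of Theorem \ref{flin}}

There is a unique $S\in x\,\cc(\rho)[[x]]$ with $S\circ T-S=M\circ T$. Its coefficients have finite poles only at roots of unity. The series $S\circ\tau$ solves the same equation. Hence $S\circ\tau=S$ and $S-S\circ\sigma=M$. The last identity shows that $S$ is regular at $\rho=\infty$.

At a root of unity $W\mu=0$, so $W=a\mcd$ with $a$ in the fraction field. By (\ref{W}),
$$a\,\mcd S=\frac{W}{\exp W-1}\sum_{j=1}^rM\circ T^j .$$
The right side is regular, after division by $\mu^{m+1}$ in the case $\zeta=1$. By Lemma \ref{galois}, at all but finitely many resonances it is divisible by $\mu-\mu_\zeta$. At a resonance, $a$ is $\mu-\mu_\zeta$ times a unit. Thus $\la\,\mcd S$ is tame. It is $\tau$-invariant, so $\mcd S$ is rational by Lemma \ref{alg}. Hence $\mcd M$ is rational.

Write $M=\sum_jw^{2j+1}b_j(x)$. By (\ref{w}), the coefficient of $w^{2j}$ in $\mcd M$ is $(j+\frac12)b_jP'/P$ plus a rational combination of $b_{j-1}$ and $b'_{j-1}$. By induction all the $b_j$ are rational.

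On a generic $C_\mu$ the sum $\sum_{|j|\le n}\mcd M\circ T^j$ telescopes. Since $\mcd S$ has finitely many poles, the sum $\sum_{|j|\le n}M\circ T^j$ is regular at any given point with $x\ne0$, for large $n$. By Lemma \ref{focus}, $M$ has poles only over the simple base points, and $M+M\circ T$ is regular at each $p_e$. Now apply Lemma \ref{rat}. \qed

\section{Proof of main theorems}

\subsection{Normalization and an a priori estimate}

We may take $J$ compact. Suppose that Theorem \ref{main} fails. Then there is a sequence of $J$-integrable billiards $f$, not of pencil type, converging in $C^\infty$ to some $f_{c_0}$. We omit the index of the sequence and pass to subsequences freely.

Let $\mct$ be the space of all $v_F$ with $F$ real, for the pencil $c_0$. Let $\mathcal E$ be the space of polynomials $F_3X^3+F_4X^4+\bar F_3Y^3+\bar F_4Y^4$. If $c_0\ne0$, no non-zero element of $\mathcal E$ vanishes at all four base points. For every $c_0$, the space $\mathcal E$ is a complement to the 11-dimensional space of quartics $Q_0F_1-Q_1F_0$. So $\mct$ is the direct sum of $\{v_F:F\in\mathcal E\}$ and the tangent space to the 9-dimensional manifold of billiards of pencil type. By the implicit function theorem, after projective transformations tending to the identity we have
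$$f=f_c+v_F+\xi,\qquad c\to c_0,\quad F\in\mathcal E,\quad\xi\perp\mct\ \text{ in }L^2 .$$
Here $v_F$ is computed for the pencil $c$, and $F$, $\xi$ tend to zero. Put $\delta=|F|^2+\|\xi\|_0>0$ and $M=L\xi+q(F)$.

\begin{proposition}\label{apriori}
One has $\|\xi\|_s=O(\delta)$ for every $s$. For fixed $p/r\in J$, the sums of $M$ over the $(p,r)$-orbits of $f_c$ are $o(\delta)$.
\end{proposition}
\begin{proof}
Interpolation gives $\|\xi\|_s=O(\delta^{3/4})$ for every $s$. So the maps $T$ of $f$ and $f_c$ differ by $O(\delta^{1/2})$. Consider a $(p,r)$-orbit of $f$ with $p/r\in J$ and $r\le\delta^{-1/8}$. The function $1/\mu$ is smooth on the closed annulus, and it varies by $o(1)$ along the orbit. Rotation numbers are means of a continuous function over invariant measures, so they pass to weak limits. Hence the orbit is close to the graph $t=2\pi p/r$. In the coordinates $(\theta,t)$ we then see that it is $O(r^2\delta^{1/2})$-close to the $(p,r)$-orbit of $f_c$ with the same initial $\ph$.

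For the billiard $f$ we have $\Delta(\mu+F/Q_0^2)=M+O(\delta^{5/4})$, by Lemma \ref{second}. The left side has zero sum over the orbit. Since the initial $\ph$ is arbitrary, the sums of $M$ over all $(p,r)$-orbits of $f_c$ are $O(r^3\delta^{5/4})$.

In the notation of Lemma \ref{poisson}, we get $m_k=O(k^2\delta^{5/4})$ for $0<|k|\le\delta^{-1/8}$. Also $m_k=O(|k|^{-N})$ for every $N$. Splitting the sum at a small power of $1/\delta$, we find $\sum|k|^sm_k=O(\delta)$. Lemma \ref{poisson} and (\ref{L}) now give $\|\xi\|_s=O(\|\xi\|_3+\delta)$. One more interpolation finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}: case of a non-circular pencil}\label{noncirc}

Let $c_0\ne0$. By Proposition \ref{apriori}, the pairs $(F/\sqrt\delta,\xi/\delta)$ converge to a pair $(F_*,\xi_*)\neq0$. The density $L\xi_*+q(F_*)$ is smooth and balanced on $J$. Apply Theorem \ref{lin} with $m=2$, and compare the coefficients of $\mu^2$ using (\ref{top}) and Lemma \ref{second}. On $\gamma$ we get
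$$F_*^2/P^4=-G/P^3+\mathrm{const}.$$
So $F_*$ vanishes at every simple base point, and hence $F_*=0$. Theorem \ref{lin} with $m=1$ now gives $L\xi_*=Lv_G$ for a quartic $G$, which we may take real. Since $\ker L\subset\mct$, we get $\xi_*\in\mct$. But $\xi_*\perp\mct$, so $\xi_*=0$. This is a contradiction.

\subsection{Proof of Theorem \ref{main}: case of the circular pencil}

Let $c_0=0$. The space $\mct$ is invariant under rotations. It contains the constant mode of $h$ and all the modes $\pm1,\pm2$ of $h$ and $g$. Let $\xi_k\in\cc^2$ be the Fourier coefficients of $\xi$. Give $c$, $F_k$, $\xi_k$ the weights $2$, $k$, $k$, and give their conjugates the opposite weights. Put $\eps=|c|+|F|+\delta$.

{\it Step 1: the equations.} For $p/r\in J$, solve $\ph\circ T^r=\ph+2\pi p$ for $\psi$ near $2\pi p/r$. Let $E(\ph)$ be the resulting value of $\rho\circ T^r-\rho$. The derivatives of the iterates of a shear grow polynomially. So $E$ is defined when $r$ is less than a small power of $1/\eps$. Its derivatives of each fixed order in $(c,F,\xi)$ are bounded by a power of $r$, with $\xi$ measured in a suitable $C^s$ norm. The periodic orbits of $f$ are localized as in Proposition \ref{apriori}, so $J$-integrability gives $E=0$.

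By Lemma \ref{second}, as a function of $(c,F,\xi)$, we have $E=O(|F|^2)$ when $\xi=0$. More precisely, the terms of $E$ that are linear in $\xi$ or quadratic in $F$ equal the orbit sum of $L\xi+q(F)$ divided by $\partial_\rho\mu$. Taylor's formula gives
\begin{equation}\label{taylor}
0=E^{(1)}(\xi)+E^{(2)}+\dots+E^{(n)}+O(r^{C_n}\delta\eps^{n-1}).
\end{equation}
Here $E^{(j)}$ has degree $j$, and each of its monomials contains a factor $\xi$ or two factors $F$. By rotation invariance, a monomial contributes only to the harmonic given by its total weight.

Choose $k_0\geq4$ so that for $k>k_0$ two fractions with denominator $k$ lie in $J$. By (\ref{L0}), for $|k|>k_0$ the $k$-th harmonics of the two corresponding terms $E^{(1)}$ determine $\xi_k$, with a loss of at most a power of $|k|$. Similarly any one fraction determines $\xi_0$. So for each fixed $k$ of these two kinds, $\xi_k=O(\eps\delta+|F|^2)$. Together with Proposition \ref{apriori} this gives
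\begin{equation}\label{low}
\delta=O\Bigl(|F|^2+\max_{3\le k\le k_0}|\xi_k|\Bigr).
\end{equation}

{\it Step 2: the scale.} With $j=3,4$ and $3\le k\le k_0$, set
$$\nu=\max\bigl(|c|^{1/2},|F_j|^{1/j},|\xi_k|^{1/k}\bigr),\qquad\delta_*=\max\bigl(|F_j|^2\nu^{-2j},|\xi_k|\nu^{-k}\bigr).$$
Then $\nu\to0$. By (\ref{low}) we have $0<\delta_*\le1$, $\delta=O(\delta_*\nu^3)$ and $\eps=O(\nu^2)$.

{\bf Claim.} {\it For all $N\ge1$ and $s$, one has $\xi_k=O(\delta_*\nu^{|k|})$ for $|k|<N$. The tail of $\xi$, formed by the harmonics $|k|\ge N$, is $O(\delta_*\nu^{N-1/2})$ in $C^s$.}

For $N=1$ this follows from Proposition \ref{apriori}. Assume it for some $N$, and take $n$ large in (\ref{taylor}). A non-linear term containing the tail has another factor of size $O(\nu^2)$. So it is $O(r^C\delta_*\nu^{N+1})$, as is the remainder. A non-linear monomial of weight $k$ without the tail is $O(r^C\delta_*\nu^{|k|})$. Hence, for small $\eta>0$,
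$$\xi_k=O\bigl(|k|^C\delta_*\nu^{\min(|k|,N+1)}\bigr),\qquad k_0<|k|\le\nu^{-\eta}.$$
For $0<|k|\le k_0$ this holds by the definition of $\delta_*$. If $\eta$ is small enough, the harmonics $N+1\le|k|\le\nu^{-\eta}$ add up to $O(\delta_*\nu^{N+1/2})$ in $C^s$. By Proposition \ref{apriori}, the higher harmonics are smaller than $\delta$ times any power of $\nu$. The claim follows.

{\it Step 3: the non-linear limit.} By the claim we may assume that $c\nu^{-2}$, $F_j\nu^{-j}$ and all $\xi_k\nu^{-k}$ with $k>0$ converge. The limits define a number $c_\infty$, a combination $F_\infty$ of $X^3$ and $X^4$, and a series $\xi_\infty\in x^3\cc[[x]]^2$. Consider the formal billiard $f_{c_\infty}+v_{F_\infty}+\xi_\infty$, where $P=1+c_\infty x^2$.

Fix $p/r\in J$ and $k>0$, and divide the $k$-th harmonic of (\ref{taylor}) by $\nu^k$. Only the monomials whose factors all have positive weight survive in the limit. Their sum is the coefficient of $x^k$ in the series $E_\zeta$ of this formal billiard, where $\zeta=e^{2\pi ip/r}$. So Theorem \ref{formal} applies and gives $v_{F_\infty}+\xi_\infty=0$.

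If $F_\infty\ne0$, the lowest term of $v_{F_\infty}$ is a non-zero element of $\mct\otimes\cc$. Every term of $\xi_\infty$ is orthogonal to this space. Therefore $F_\infty=0$ and $\xi_\infty=0$. By the choice of $\nu$ it follows that $|c_\infty|=1$ and $\delta_*\to0$.

{\it Step 4: the second limit.} Now take the limits of $F_j\nu^{-j}/\sqrt{\delta_*}$ and $\xi_k\nu^{-k}/\delta_*$. They define a pair $(F_*,\xi_*)\neq0$ of the same kind. Divide the $k$-th harmonic of (\ref{taylor}) by $\delta_*\nu^k$. In the limit we find that $L\xi_*+q(F_*)$ satisfies the assumption of Theorem \ref{flin} for the one-sided pencil $c_\infty$. As in Subsection \ref{noncirc}, $F_*$ vanishes at the two simple base points $\pm e$. It is a combination of $X^3$ and $X^4$, so $F_*=0$. Theorem \ref{flin} with $m=1$ then gives
$$L\xi_*=-\Delta(G/Q_0^2),\qquad\deg G\le4 .$$

Give $X$ and $Y$ the weights $1$ and $-1$. For the circular pencil, $\Delta$ annihilates no non-zero function of non-zero weight. Looking at the lowest power of $x$, we conclude that $G$ has no terms of negative weight. We remove its terms of weight zero by subtracting a combination of $Q_0^2$, $Q_0Q_1$ and $Q_1^2$. The operator $L$ is injective on $x\cc[[x]]^2$, so $\xi_*=v_G$. If $G\neq0$, the lowest term of $v_G$ is a non-zero element of $\mct\otimes\cc$, which is impossible. Hence $\xi_*=0$. This contradiction proves Theorem \ref{main}. \qed

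\subsection{Proof of Corollaries \ref{c1}, \ref{c2} and \ref{c3}}

Corollaries \ref{c1} and \ref{c2} follow from Theorem \ref{main} and Example \ref{ex}.

Suppose that Corollary \ref{c3} fails for a sequence of curvatures $K\to0$. We may assume that the corresponding ovals converge to some $\gamma\in\mathcal K$. Their billiard maps are area-preserving twist maps, for which we use three standard facts. Invariant graphs are uniformly Lipschitz. In a foliated annulus, the leaves with rational rotation number consist of periodic points. An invariant graph that has irrational rotation number, or consists of periodic points, is the only one with its rotation number.

It follows that the limits of the leaves form a continuous foliation of a grazing annulus by invariant graphs of the Euclidean billiard in $\gamma$. The theorem of \cite{oa1,oa2} says that a smooth positively curved plane table with such a foliation is an ellipse. So the dual billiards converge to one of pencil type. By Proposition \ref{fol} they are $J$-integrable for a fixed interval $J$. By Theorem \ref{main}, all but finitely many of the ovals are conics, a contradiction. \qed

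\begin{thebibliography}{99}
\bibitem{adk} A. Avila, J. De Simoi, V. Kaloshin, An integrable deformation of an ellipse of small eccentricity is an ellipse, Ann. of Math. 184 (2016).
\bibitem{b1} M. Bialy, Convex billiards and a theorem by E. Hopf, Math. Z. 214 (1993).
\bibitem{b2} M. Bialy, Hopf rigidity for convex billiards on the hemisphere and hyperbolic plane, Discrete Contin. Dyn. Syst. 33 (2013).
\bibitem{bm1} M. Bialy, A. E. Mironov, Angular billiard and algebraic Birkhoff conjecture, Adv. Math. 313 (2017).
\bibitem{bm2} M. Bialy, A. E. Mironov, Algebraic Birkhoff conjecture for billiards on sphere and hyperbolic plane, J. Geom. Phys. 115 (2017).
\bibitem{bm3} M. Bialy, A. E. Mironov, The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables, Ann. of Math. 196 (2022).
\bibitem{bol} S. V. Bolotin, Integrable billiards on surfaces of constant curvature, Math. Notes 51 (1992).
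\bibitem{bmmt} A. Bolsinov, V. Matveev, E. Miranda, S. Tabachnikov, Open problems, questions, and challenges in finite-dimensional integrable systems, arXiv:1804.03737.
\bibitem{gl} A. Glutsyuk, On polynomially integrable Birkhoff billiards on surfaces of constant curvature, J. Eur. Math. Soc. 23 (2021); arXiv:1706.04030.
\bibitem{gl2} A. Glutsyuk, On rationally integrable planar dual and projective billiards, arXiv:2112.07056.
\bibitem{gs} A. Glutsyuk, E. Shustin, On polynomially integrable planar outer billiards and curves with symmetry property, Math. Ann. 372 (2018).
\bibitem{hm} H. Hironaka, H. Matsumura, Formal functions and formal embeddings, J. Math. Soc. Japan 20 (1968).
\bibitem{hor} L. H\"ormander, The Analysis of Linear Partial Differential Operators I, Springer, 1983.
\bibitem{hu} G. Huang, Interior caustics and rigidity near noncircular ellipses, arXiv:2610.24848.
\bibitem{hks} G. Huang, V. Kaloshin, A. Sorrentino, Nearly circular domains which are integrable close to the boundary are ellipses, Geom. Funct. Anal. 28 (2018).
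\bibitem{jou} J.-P. Jouanolou, \'Equations de Pfaff alg\'ebriques, Lecture Notes in Math. 708, Springer, 1979.
\bibitem{ks} V. Kaloshin, A. Sorrentino, On the local Birkhoff conjecture for convex billiards, Ann. of Math. 188 (2018).
\bibitem{kov} I. Koval, Local strong Birkhoff conjecture and local spectral uniqueness of almost every ellipse, Invent. Math. (2026).
\bibitem{oa1} OpenAI, Continuous phase foliations create analytic caustic collars, preprint, September 2026, github.com/openai/math.
\bibitem{oa2} OpenAI, Rigidity of smooth billiards with a continuous caustic collar, preprint, September 2026, github.com/openai/math.
\bibitem{por} H. Poritsky, The billiard ball problem on a table with a convex boundary, Ann. of Math. 51 (1950).
\bibitem{tab} S. Tabachnikov, Introducing projective billiards, Ergodic Theory Dynam. Systems 17 (1997).
\end{thebibliography}

\end{document}
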